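\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,tikz}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}
\setlist{noitemsep,topsep=3pt}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}

\newcommand{\PlH}{\operatorname{Pl\text{-}Holant}}
\newcommand{\PlC}{\operatorname{Pl\text{-}\#CSP}}
\newcommand{\Holant}{\operatorname{Holant}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\numP}{{\rm \#P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ii}{\mathfrak{i}}
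\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Wires in Flat Tensors Lead to a Planar Holant Dichotomy\\ on Every Domain Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a complexity dichotomy for planar Holant problems and planar \#CSP on every finite domain. The signatures may have any arity and any algebraic complex values. We assume that they are closed under conjugate reflection, and that planar gadgets cannot single out a part of the domain. Every such problem is either \numP-hard, or its value is a product of powers of Pfaffians and of one further factor, which lies in a fixed finitely generated group. In the second case the problem is low for PP, so the two cases are disjoint unless the counting hierarchy collapses. In this sense the Pfaffian of the FKT algorithm accounts for all planar tractability in this class, up to a factor with only polynomially many possible values.

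The main ingredient is a normal form. Outside the hard case, every signature is a planar network of Ising couplings and one tensor whose reduced matrices on intervals are multiples of projections. Tensors of the latter kind carry a perfect matching of some of their legs, which we call wires, and wires compose under planar contraction.
\end{abstract}

\section{Introduction}

A Holant problem asks for the contraction of a tensor network whose tensors, called signatures, come from a fixed finite set. Counting matchings, colorings and orientations are problems of this kind, and so is every counting constraint satisfaction problem (\#CSP). Some of them are \numP-hard in general and easy on planar graphs. The standard reason is the FKT algorithm, which writes the number of planar perfect matchings as a Pfaffian, combined with Valiant's holographic reductions~\cite{Val}. A guiding question of the subject is how much of planar tractability this explains.

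On the Boolean domain much is known. For planar \#CSP, Cai and Fu~\cite{CF} showed that matchgates explain all of it. For Holant problems there are further planar algorithms~\cite{CFGW}. Cai and Fan~\cite{CaiFan} classified a family of planar 3-regular bipartite problems, where every additional easy case again ends in a Pfaffian.

On larger domains, and without planarity, there are now full classifications of \#CSP~\cite{CC} and of Holant problems~\cite{Zhou}. The planar theory lags far behind. Its most general results are the recent dichotomies of Liu and Meng~\cite{LM} and of Cai and Tang~\cite{CT}, for a single symmetric binary function with nonnegative values. One obstacle is symmetry. Hardness proofs usually cut the domain down to two elements, and Cai, Maran and Young~\cite{CMY} showed that quantum automorphisms can prevent every planar gadget from separating domain elements; see also~\cite{CMT}. Another obstacle is the lack of mirror images. For general signature sets, Whistler~\cite{Whi} proved that planar tractability is undecidable unless $\mathrm{FP}=\numP$.

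In this paper we assume that conjugate mirror images are present, and we treat the case where the first obstacle is at its worst: no gadget distinguishes any part of the domain. We allow every domain size, every arity, and arbitrary signs and phases. We prove that each such problem is either \numP-hard, or its value has the form
\[
u\cdot\prod_j \Pf(M_j)^{k_j},
\]
where $u$ is zero or lies in a fixed finitely generated group. A Gauss sum is a typical example of $u$. The result covers, for instance, every set of real symmetric constraint functions with a transitive automorphism group, and every real edge-coloring model whose symmetry group acts irreducibly.

The main difficulty is that the two factors can be entangled. The domain need not split as a product, and the Ising spins behind a Pfaffian may be defined only relative to other variables, which are themselves in superposition. We never try to split the domain. Instead we split each edge lengthwise into \emph{prime strands}. We show that, unless the problem is \numP-hard, a prime strand either admits no tunable coupling or behaves exactly like several identical copies of the Ising model. We then follow the strands of the second kind through a signature by means of its reduced matrices.

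Two limitations should be stated at once. We prove that the factor $u$ is computable with an oracle that is low for PP, but we do not prove that it is computable in polynomial time. Also, our hypotheses exclude problems in which gadgets distinguish domain elements, and bipartite problems without mirror images such as those of~\cite{CaiFan}.

We use several ideas from elsewhere. Factoring a strand through an intermediate algebra comes from subfactor theory~\cite{Bis,CHJP}. Interpolation by words and the use of reduced matrices have non-planar counterparts in~\cite{Zhou}. Powers of the Ising model arise for nonnegative matrices in~\cite{LM,CT}. The quadratic vector fields of Section~\ref{sec:four} are familiar from Jordan pairs and Euler-symmetric varieties~\cite{FH}. The use of Euler tours and interlacement in Section~\ref{sec:eval} goes back to Kotzig and Bouchet~\cite{Bou}.

\section{Preliminaries and Our Main Theorem}

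Fix $q\ge2$ and let $V=\C^q$. A \emph{signature} is a function $f:[q]^n\to\Qb$. A \emph{signature grid} $\Omega$ over a set $\F$ is a plane graph in which each vertex $v$ carries some $f_v\in\F$, whose inputs are the incident edges in counterclockwise order from a specified edge. The problem $\PlH(\F)$ is to compute
\[
\Holant(\Omega)=\sum_{\sigma:E\to[q]}\ \prod_v f_v(\sigma|_{E(v)}).
\]
The problem $\PlC(\F)$ is $\PlH(\F\cup\{=_1,=_3\})$, where $=_n$ is the equality of arity $n$. A \emph{gadget} is a grid with dangling edges on its outer face. We identify it with the signature that it defines.

Put $f^\dagger(x_1,\dots,x_n)=\overline{f(x_n,\dots,x_1)}$. We call $\F$ \emph{reflection-closed} if $f^\dagger\in\F$ for all $f\in\F$. This holds for real symmetric signatures and for Hermitian matrices. It may also be assumed for all real signatures when the order of inputs is not tied to the embedding.

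We call $\F$ \emph{irreducible} if every binary gadget of $\PlH(\F)$ is a multiple of the identity. We call it \emph{transitive} if every unary gadget of $\PlC(\F)$ is constant. The first holds if $\F$ is invariant under an orthogonal group acting irreducibly on $V$. The second holds if the automorphism group of $\F$, or just its quantum automorphism group, is transitive.

\begin{theorem}\label{thm:main}
Let $\F$ be a finite reflection-closed set of signatures on any finite domain. Let $\Pi$ be $\PlH(\F)$ with $\F$ irreducible, or $\PlC(\F)$ with $\F$ transitive. Then $\Pi$ is \numP-hard, or else the following holds.

There are a finite set $\mathcal G$ with $\PlH(\mathcal G)\le_T\Pi$, a finitely generated group $\mathcal U\subset\Qb^\times$, and a polynomial-time algorithm with oracle $\PlH(\mathcal G)$ such that:
\begin{enumerate}
\item every oracle answer lies in $\mathcal U\cup\{0\}$;
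\item on input $\Omega$, the algorithm finds $u\in\mathcal U\cup\{0\}$, skew-symmetric matrices $M_j$ with entries from a fixed finite set, and integers $1\le k_j\le2\log_2q$ such that
\[
\Holant(\Omega)=u\cdot\prod_j\Pf(M_j)^{k_j}.
\]
\end{enumerate}
In this case $\Pi\in\mathrm{FP}^{\mathrm{LWPP}}$, and $\Pi$ is not \numP-hard unless the counting hierarchy collapses to $\mathrm{PP}$.
\end{theorem}

A language is in LWPP if some GapP function vanishes outside it and, on it, takes a nonzero polynomial-time computable value that depends only on the input length. This class is low for PP~\cite{FFK}.

The following problem shows both factors in their simplest form. Let $\omega=e^{2\pi\ii/3}$.

\medskip
\noindent\textbf{Problem:} \texttt{Spins-and-Phases}.

\noindent\textbf{Input:} A plane graph $G$ and signs $s_{uv}=\pm1$ on its edges.

\noindent\textbf{Output:} $\displaystyle\sum_{(a,b):V(G)\to\mathbb Z_2\times\mathbb Z_3}\ \prod_{uv\in E(G)}\bigl(1+[a_u=a_v]\bigr)\,\omega^{s_{uv}(b_u-b_v)^2}$.
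\medskip

\noindent The sum over $b$ is zero or a power of $\sqrt3$ times a root of unity. The sum over $a$ is an Ising partition function. On an $n$-cycle it equals $3^n+1$, so it does not stay in any finitely generated group.

Our hardness proofs start from two known results.
\begin{itemize}
\item (Vertigan~\cite{Ver}) For real algebraic $x,y>1$ with $(x-1)(y-1)\notin\{1,2\}$, evaluating the Tutte polynomial of a planar graph at $(x,y)$ is \numP-hard.
\item (Cai and Fu~\cite{CF}) For $q=2$, $\PlC(\F)$ is \numP-hard unless all of $\F$ is affine, all of $\F$ is of product type, or all of $\F$ consists of Hadamard transforms of matchgate signatures.
\end{itemize}

\subsection{Available tensors}

The \emph{available} tensors form the smallest class that contains the gadgets of $\Pi$ and is closed under the following operations:
\begin{enumerate}[label=(\roman*)]
\item planar composition, $\dagger$, and multiplication by algebraic numbers;
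\item given available operators $x_1,\dots,x_r$ on one space $V^{\otimes m}$, taking any algebraic point of the Zariski closure of the set of scalar multiples of words in the $x_i$.
\end{enumerate}

\begin{lemma}\label{lem:interp}
If $\mathcal G$ is a finite set of available tensors, then $\PlH(\mathcal G)\le_T\Pi$.
\end{lemma}
\begin{proof}
The operation $\dagger$ commutes with the others, so only (ii) needs an argument. Suppose the new tensor $y$ occurs $n$ times. The tensors $x^{\otimes n}$, with $x$ a word, lie in a symmetric power of dimension $n^{O(1)}$. Extend words one letter at a time, keeping those that enlarge the span. This finds in polynomial time a basis given by words of polynomial length. The span contains $y^{\otimes n}$, and the value of the grid is linear in $y^{\otimes n}$.
\end{proof}

Let $x$ be available and positive, by which we always mean positive semidefinite. The closure of $\{cx^n\}$ is irreducible. It contains the support projection of $x$, the square root of $x$, and the limit of its normalized powers. So these are available. A constructible set over $\Qb$ is called available if all its algebraic points are.

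\subsection{Strands and boxes}

Linear combinations of gadgets form a spherical $C^*$-tensor category, because $\F$ is reflection-closed. We use the standard calculus of shaded diagrams, that is, its Q-system completion~\cite{CHJP}.

A \emph{shading} is a connected Q-system (a $C^*$-Frobenius algebra containing the unit object once) whose support projection, unit and multiplication are available. A \emph{strand} is a bimodule between two shadings whose support projection and actions are available. Strands are multiplied by relative tensor product, written $XY$, and $\bar X$ denotes the dual. A \emph{box} with legs $X_1,\dots,X_n$ is a morphism from the unit to $X_1\cdots X_n$. By bending legs we also regard a box as a linear map. A strand is \emph{simple} if its only endomorphisms are scalars. We need the following standard facts~\cite{Bis,CHJP,Jon,Liu,PP}.

\begin{enumerate}[label=(S\arabic*)]
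\item Diagrams are invariant under isotopy of the sphere. Each $\End(Y)$ is a finite-dimensional $C^*$-algebra with a faithful trace. The dimension $d(Y)=\tr\one$ is multiplicative, and nonzero projections have trace at least $1$. If $X$ is simple and $\rho\in\End(YX)$ is positive, then $\rho\le d(X)\,(\tr_X\rho)\otimes\one$.
\item A diagram of available boxes is available: draw each shaded region as a network of multiplications. A closed diagram over a fixed finite set of such boxes translates in polynomial time into a grid of linear size over a fixed finite set of available tensors, up to a product of fixed nonzero scalars.
\item Let $X$ be simple. A \emph{2-box} is an element of $\End(X\bar X)$. Let $e$ be the projection onto the unit. Then $ez=ze=\varepsilon(z)e$ for a scalar $\varepsilon(z)$. Rotation by one leg identifies 2-boxes with $\End(\bar XX)$ and so gives a second product $*$, which we scale to have unit $e$. We have $z*\one=\tr(z)\one$. The half turn $z\mapsto\tilde z$ reverses both products, and $\tr((h*z)z')=\tr(z(\tilde h*z'))$. If $z,z'$ are positive, so is $z*z'$.
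\item For any strand $Y$, the strand $Y\bar Y$ is a $C^*$-algebra. An endomorphism of it is \emph{bipositive} if it and its rotation are both positive. It is then a completely positive map. If it also fixes the unit, it has norm $1$, and its powers converge to a bipositive projection onto a $*$-subalgebra. If $X$ is simple, an available bipositive projection other than $e$ and $\one$ gives an available unitary $X\cong X'X''$, with $X',X''$ simple and of dimension at least $\sqrt2$.
\end{enumerate}

A simple strand $X$ with $d(X)>1$ is \emph{prime} if $e$ and $\one$ are its only nonzero available bipositive projections. This property is shared by $X$ and $\bar X$.

If $\F$ is irreducible, then $V$ is simple. If $\F$ is transitive, the equalities make $V$ a shading, and $V\cong X\bar X$ with $X$ simple. In both cases (S4) writes $V$ as a product of primes. After orienting its edges, \emph{every instance of $\Pi$ is therefore a closed diagram over a fixed finite set of available boxes with prime legs.} This is the only place where irreducibility or transitivity is used.

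\begin{definition}
A prime strand is \emph{soft} if some irreducible available set of 2-boxes contains both $e$ and $\one$. Otherwise it is \emph{rigid}.
\end{definition}

For the product $*$ there is a largest connected available algebraic group of 2-boxes, because two such groups generate another. Let $\cV_*$ be its closure. This is available, since the group has a finitely generated dense subgroup. Every irreducible available set containing $e$ lies in $\cV_*$, since its invertible elements generate a connected group. Define $\cV_\circ$ in the same way for composition, with $\one$ in place of $e$.

\begin{lemma}\label{lem:rigid}
If $X$ is rigid, an available bipositive 2-box $x$ with $\varepsilon(x)=1$ equals $e$ or $\one$. If $X$ is soft, then $\cV_*=\cV_\circ$, and this variety contains every available $z$ with $\varepsilon(z)\ne0$ or $\tr z\ne0$.
\end{lemma}
\begin{proof}
Suppose $x\ne e,\one$. By (S4) and primality its powers converge to $e$, so $x\in\cV_*$. Likewise its normalized $*$-powers converge to a multiple of $\one$. So $\one\in\cV_*$, and $X$ is soft.

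If $X$ is soft, both varieties contain $e$ and $\one$, so each contains the other. If $\varepsilon(z)\ne0$, the irreducible set $z\cV_*$ contains $e$ and $z$. If $\tr z\ne0$, use $z*\cV_*$ instead.
\end{proof}

\begin{lemma}\label{lem:root}
Let $Z\in\C[t_1,\dots,t_n]$ be nonzero. Suppose that for each $i$, and a Zariski dense set of values of the other variables, $Z$ is the $k_i$th power of an affine function of $t_i$. Then $Z=c\prod_kP_k^k$, where $P_k$ is multi-affine in the variables with $k_i=k$.
\end{lemma}
\begin{proof}
If $Z$ depends on $t_i$, its generic specialization has one root, of multiplicity $k_i$. So exactly one irreducible factor of $Z$ involves $t_i$. This factor is affine in $t_i$ and has multiplicity $k_i$.
\end{proof}

\section{Dichotomy for a Soft Strand}

Throughout this section $X$ is a soft prime, $d=d(X)$, and $\cV=\cV_*=\cV_\circ$.

\subsection{Four legs}\label{sec:four}

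Let $\mathrm{TL}(\delta)$ be the Temperley--Lieb calculus, in which a loop has value $\delta$. Let $\phi_t=e+t(\one-e)$ be its 2-boxes, with $\phi_\infty=\one-e$.

\begin{theorem}\label{thm:four}
Unless $\Pi$ is \numP-hard, $d^2=2^k$ for an integer $k\ge1$, and there are orthogonal projections $p_0=e,p_1,\dots,p_k$ with the following properties. The available 2-boxes are the algebraic multiples of $\Phi_t=\sum_jt^jp_j$ and $\Phi_\infty=p_k$. Every closed diagram of boxes $\Phi_t$ has as its value the $k$th power of the same diagram of boxes $\phi_t$ in $\mathrm{TL}(\sqrt2)$. In particular $\tr(\Phi_s\Phi_t)=(1+st)^k$.
\end{theorem}

\begin{proof}
The cone $\cV$ is irreducible, smooth at $e$, and closed under both products, under $\dagger$ and under the half turn. Let $W$ be its linear span, and let $\cV_1=\{z\in\cV:\varepsilon(z)=1\}$.

\medskip\noindent\textbf{Step 1: coordinates.}
Let $\fa$ be the tangent space of $\cV_1$ at $e$. Composition with an element of $\cV_1$ preserves $\cV_1$ and fixes $e$. So $\fa$ is an ideal of the $C^*$-algebra $W$, and $\fa=pW$ for a central projection $p\ne0$.

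The map $z\mapsto zp$ from $\cV_1$ to $\fa$ is multiplicative, and its derivative at $e$ is the identity. Its local inverse $\Gamma=\sum_j\Gamma_j$, with $\Gamma_j$ homogeneous of degree $j$, is multiplicative too. Put $p_j=\Gamma_j(p)$. From $\Gamma(tp)\Gamma(T)=\Gamma(tT)$ we get $p_i\Gamma_j=\delta_{ij}\Gamma_j$. So the $p_j$ are orthogonal idempotents, and only finitely many are nonzero.

Hence $\Gamma$ is a polynomial map. Its image is closed and dense in $\cV_1$, so $\Gamma:\fa\to\cV_1$ is an isomorphism. It commutes with $\dagger$, and $\Gamma(p)=\one$. Put $\Phi_t=\Gamma(tp)$, and grade $W$ by the subspaces $p_jW$.

\medskip\noindent\textbf{Step 2: quadratic vector fields.}
For $h\in\fa$, the operator $M_h:z\mapsto h*z$ on $W$ generates automorphisms of $\cV$. Thus
\[
M_h\Gamma(T)=\tr(\tilde hT)\,\Gamma(T)+\partial_{v_h(T)}\Gamma(T)
\]
for a polynomial vector field $v_h$ on $\fa$. The component of $M_h$ that raises degree by $j$ corresponds to the part of $v_h$ of degree $1-j$. So $j\le1$, and the raising part is $R_h:\Gamma(T)\mapsto\partial_h\Gamma(T)$.

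For the form $\tr(zz')$, the transpose of $M_h$ is $M_{\tilde h}$. So $M_h$ lowers degree by at most one, and its lowering part is $L_{\tilde h}$, where $L_S$ denotes the transpose of $R_S$. We obtain
\begin{equation}\label{eq:field}
L_S\Gamma(T)=\tr(ST)\Gamma(T)-\partial_{Q_S(T)}\Gamma(T),\qquad v_h(T)=h+p(h*T)-Q_{\tilde h}(T),
\end{equation}
with $Q_S(T)$ linear in $S$ and quadratic in $T$. Since $h*\one$ is a multiple of $\one$, we have $v_h(p)=0$, that is,
\begin{equation}\label{eq:fixed}
h+p(h*p)=Q_{\tilde h}(p).
\end{equation}

Composing with $\Gamma(a)$ and $\Gamma(b)$ gives $Q_S(aTb)=a\,Q_{bSa}(T)\,b$. Write $\fa=\bigoplus_iM_{n_i}(\C)$. By the first fundamental theorem of invariant theory, the $i$th block of $Q_S(T)$ is
\[
\gamma_i\,T_iS_iT_i+\sum_j\lambda_{ij}\tr(S_jT_j)\,T_i,
\]
where we take $\gamma_i=0$ if $n_i=1$.

The $R_S$ commute, hence so do the $L_S$ and the fields $Q_S$. Computing $\varepsilon(L_{S'}L_S\Gamma(T))$ in both orders shows that $\lambda_{ij}=\lambda_{ji}$. Put $x_j=\tr S_j$ and $\ell_i=\sum_j\lambda_{ij}x_j$, and define $x_j',\ell_i'$ similarly from $S'$. At $T=p$, the $i$th block of $[Q_S,Q_{S'}]=0$ reads
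\[
\gamma_i(\ell_i'S_i-\ell_iS_i')+\sum_j\lambda_{ij}(x_j\ell_j'-x_j'\ell_j)\,I_{n_i}=0 .
\]
If $\gamma_i\ne0$, choose $S_i'$ outside the span of $I_{n_i}$ and $S_i$. This gives $\ell_i=0$, so the $i$th row of $\lambda$ vanishes. For every $i$ we then get $\lambda_{jl}(\lambda_{ij}-\lambda_{il})=0$. So $\lambda_{jl}\ne0$ forces columns $j$ and $l$ to be equal.

It follows that $\fa$ is a direct sum of ideals $\fb$ on which $Q$ acts separately, each of one of two types:
\begin{itemize}
\item \emph{linear type}: $Q_S(T)=\lambda\tr(ST)\,T$;
\item \emph{matrix type}: $\fb=M_n(\C)$ with $n\ge2$, and $Q_S(T)=\gamma\,TST$.
\end{itemize}
The constants $\lambda$ and $\gamma$ are nonzero, since $L_S$ is nilpotent.

\medskip\noindent\textbf{Step 3: there is one ideal, and it has linear type.}
Let $E$ be the degree zero part of left or right convolution by an element of $\fa$. Its flow acts linearly on the coordinate $T$. The transpose of $E$ is of the same kind, so its flow normalizes $\{R_S\}$. Hence the flow of $E$ normalizes $\{Q_S\}$, and preserves each irreducible component of
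\[
\{T:\ Q_S(T)\in\C T\text{ for all }S\}.
\]
These components are the ideals of linear type, and the matrices of rank at most one in the ideals of matrix type. So the maps $T\mapsto p(h*T)$ and $h\mapsto p(h*p)$ preserve each $\fb$. On an ideal of matrix type they have the form $T\mapsto aT+Tb$.

Let $p'$ be the unit of $\fb$. By \eqref{eq:fixed} with $h=p'$, the projection $\tilde p'$ has no component outside $\fb$. It has the same trace as $p'$, so $\tilde p'=p'$. Thus the half turn is an anti-automorphism of $\fb$.

If $\fb$ had matrix type, \eqref{eq:fixed} would express transposition on $M_n(\C)$ as a sum of two maps of the form $h\mapsto ahb$. This is impossible, as transposition needs $n^2$ such terms.

By \eqref{eq:field}, the field $v_{p'}$ is tangent to $\fb$. So $y_s=\exp_*(sp')$ satisfies $\Gamma(p')y_s=y_s$. For $s>0$ it is bipositive, by (S3) and $\tilde p'=p'$. Its normalized limit as $s\to\infty$ is an algebraic point of $\cV$, and is a bipositive projection other than $e$. By primality the limit is $\one$. Therefore $\Gamma(p')=\one$ and $\fb=\fa$.

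With $x=\tr(ST)$, equation \eqref{eq:field} now gives $L_S\Gamma_j(T)=(1-(j-1)\lambda)\,x\,\Gamma_{j-1}(T)$. Also $\varepsilon(L_S^j\Gamma_j(T))=j!\,\tr(\Gamma_j(S)\Gamma_j(T))$. As $\Gamma$ is a polynomial, $\lambda=1/k$ for an integer $k\ge1$, and
\begin{equation}\label{eq:power}
\tr\Gamma(T)=\bigl(1+\tfrac1k\tr T\bigr)^k .
\end{equation}

\medskip\noindent\textbf{Step 4: the Tutte polynomial.}
Define $\delta>1$ by $\delta^2=1+\frac1k\tr p$, so that $d=\delta^k$. Let $Z(t_1,\dots,t_n)$ be the value of a closed diagram of boxes $\Phi_{t_i}$. On $\{0,1\}^n$ the diagram is a union of loops, and $Z$ is the $k$th power of its positive value in $\mathrm{TL}(\delta)$.

Removing one box leaves an available 2-box, which has $\varepsilon\ne0$ for generic parameters and so lies in $\cV$. By \eqref{eq:power} and Lemma~\ref{lem:root}, $Z=P^k$ with $P$ multi-affine. Along an edge of the cube $\{0,1\}^n$, the rest of the diagram is a multiple of $e$ or $\one$. So along that edge $P$ is proportional to $1$ or to $1+(\delta^2-1)t_i$, exactly as the value in $\mathrm{TL}(\delta)$ is. Hence we may take $P$ to be the value in $\mathrm{TL}(\delta)$.

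On the medial graph of a plane graph, with all $t_i=\frac12$, $P$ is the Tutte polynomial at $(2,1+\delta^2)$, up to an easy positive factor. It is positive, so $P^k$ determines it. By Vertigan's theorem, $\Pi$ is \numP-hard unless $\delta^2=2$.

Suppose then that $\tr p=k$. For a nonzero projection $p''\in\fa$, the projection $\Gamma_k(p'')$ has trace $(\frac1k\tr p'')^k$. This is at least $1$ by (S1), so $p''=p$. Thus $\fa=\C p$, and $\cV$ consists of the multiples of the $\Phi_t$.

Finally let $z\ne0$ be available with $\varepsilon(z)=0$. By Lemma~\ref{lem:rigid}, both $z^\dagger z$ and $zz^\dagger$ lie in $\cV$, so they are multiples of $p_k$. This projection has trace $1$, so it is minimal. Hence $z$ is a multiple of $p_k$.
\end{proof}

\subsection{Any number of legs}

We recall the structure of $\mathrm{TL}(\sqrt2)$, taken modulo null vectors~\cite{Jon,Bra,CG}. A box with $2m$ legs is a function of $m$ spins that is invariant under the global flip. Closed diagrams are Boolean planar \#CSP sums, up to known powers of $\sqrt2$. The operators on $m$ strands form the even Clifford algebra on generators $\gamma_1,\dots,\gamma_m$, and $\phi_t$ on strands $j,j+1$ is a combination of $1$ and $\gamma_j\gamma_{j+1}$. The boxes with $2m$ legs form a half-spin representation of $\mathrm{Spin}(2m)$.

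A \emph{matchgate} is a multiple of a diagram of boxes $\phi_t$. The nonzero matchgates are the pure spinors. They form one orbit of the connected group $G$ generated by the scalars and the invertible $\phi_t$. As functions of spins, they are the Hadamard transforms of the even matchgate signatures. We use two more facts.
\begin{enumerate}[label=(M\arabic*)]
\item Group the legs into adjacent pairs, and give each pair the bit $0$ or $1$ according to the projections $\phi_0$ and $\phi_\infty$. This defines an orthonormal basis of matchgates $w_x$, with $x$ of even weight. If a matchgate has entry $1$ at $0\cdots0$, its entries are the principal Pfaffians of the skew-symmetric matrix of its entries of weight two.
\item A positive matchgate operator has the form $gPg^\dagger$, where $g$ is an invertible matchgate and $P$ is a tensor product of single strands and boxes $\phi_0,\phi_\infty$.
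\end{enumerate}

For a matchgate $v$, let $v^{[k]}$ be obtained by replacing each $\phi_t$ by $\Phi_t$ and raising the scalar to the $k$th power. By Theorem~\ref{thm:four}, $\ip{v^{[k]}}{w^{[k]}}=\ip vw^k$. So $v^{[k]}$ is well defined, depends linearly on $v^{\otimes k}$, and respects planar composition and $\dagger$. In particular, the rotation of $\Phi_t$ is a multiple of the 2-box of $\bar X$ with parameter $(1-t)/(1+t)$.

\begin{theorem}\label{thm:pure}
Unless $\Pi$ is \numP-hard, every available box whose legs alternate between $X$ and $\bar X$ equals $v^{[k]}$ for a matchgate $v$.
\end{theorem}
\begin{proof}
Let $f$ be such a box, with $2m\ge4$ legs. The function $w\mapsto\ip f{w^{[k]}}$ is a form of degree $k$ on the projective variety of pure spinors. Consider a line $\{\phi_tw_0\}$ in this variety. By Theorem~\ref{thm:four}, the form is the $k$th power of a linear form on this line and on all its translates by $G$.

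The variety is homogeneous, and its Picard group is generated by the hyperplane class. Unless the form is zero, a general translate of the line meets its reduced zero divisor transversally, by Kleiman's theorem. That divisor thus has degree one, so it is a hyperplane section. Hence there is a vector $v_f$, unique up to a $k$th root of unity, with
\[
\ip f{w^{[k]}}=\ip{v_f}w^k\quad\text{for all matchgates }w .
\]

We claim that for any two such boxes,
\begin{equation}\label{eq:inner}
\ip{f'}f=\ip{v_{f'}}{v_f}^k .
\end{equation}
Insert $\Phi_{t_1},\dots,\Phi_{t_m}$ on the $m$ pairs of legs between $f'$ and $f$. By Lemma~\ref{lem:root} the value is $P^k$ with $P$ multi-affine. The $k$th power of the coefficient of $t^x$ in $P$ is the value obtained by inserting $p_0$ or $p_k$ according to $x$.

The range of $p_k$ has dimension one, is self-dual, and is not the unit. So this insertion is zero for $x$ of odd weight, and is the projection onto $w_x^{[k]}$ for $x$ of even weight. Setting all $t_i=1$ gives $\ip{f'}f=\ip{v_{f'}}{Dv_f}^k$, where $D$ is a diagonal matrix of $k$th roots of unity.

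Apply this to the translates of $f'$ and $f$ by $G$. There are finitely many $D$, and $G\times G$ is irreducible. So a single $D$ satisfies
\[
\ip{f'}{(hg)^{[k]}f}=\ip{v_{f'}}{hDg\,v_f}^k\quad\text{for all }h,g\in G.
\]
Replace $(h,g)$ by $(hs,s^{-1}g)$. By connectedness, $\ip{v_{f'}}{hsDs^{-1}g\,v_f}$ does not depend on $s$. If both vectors are nonzero, their orbits span the representation. Then $D$ commutes with $G$, so it is a scalar. This proves \eqref{eq:inner}, which is immediate if either vector is zero.

If $v=v_f$ is a matchgate, then \eqref{eq:inner} gives $\|f-v^{[k]}\|^2=0$. Suppose that it is not. Consider a closed diagram of copies of $f$ and boxes $\Phi_t$. Its value is the $k$th power of the same diagram of copies of $v$ and boxes $\phi_t$. To see this, remove one copy of $f$ and call the rest $f'^\dagger$. Induction on the number of copies identifies $v_{f'}$, and then \eqref{eq:inner} applies.

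The Ising weight $[2,1,2]$ is neither affine nor of product type. So by the theorem of Cai and Fu, $\PlC(\{v,[2,1,2]\})$ is \numP-hard. An oracle for $\Pi$ gives the $k$th power of the value of any instance. It remains to select the right root.

As $v\ne0$, some product of boxes $\phi_{t_i}$ maps $v$ to a nonzero constant function of the spins: first make the entry at $0\cdots0$ nonzero, and then apply $\phi_0$ to every pair. Replace each $t_i$ by $1+s(t_i-1)$, and attach this product to every copy of $v$. The value becomes a polynomial $Z(s)$, where $Z(0)$ is the desired number. Moreover $Z(1)$ is a known nonzero constant times a positive number. Using powers of $\Phi_2$, we can interpolate the polynomial $Z(s)^k$. It determines $Z(1)$, and hence $Z(s)$.
\end{proof}

\textbf{From now on we assume that $\Pi$ is not \numP-hard.} Then Theorems~\ref{thm:four} and~\ref{thm:pure} hold for every soft prime. If the box in Theorem~\ref{thm:pure} is a positive operator, we may take $v$ positive, by applying the theorem to its square root.

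\begin{corollary}\label{cor:split}
Let $X$ be soft and let $Y$ be any strand.
\begin{enumerate}[label=(\alph*)]
\item An available endomorphism $R$ of $(X\bar X)Y$ that commutes with $e\otimes\one$ has the form $z\otimes y$.
\item Let $\Sigma=X\bar XX\cdots$ be an alternating word, and let $\rho\in\End(Y\Sigma)$ be available and positive. Then either $\rho$ is a tensor product of operators on $Y$ and $\Sigma$, or we can conjugate $\Sigma$ by a unitary $u^{[k]}$ so that the partial trace of $\rho$ on $YX$ is not of the form $y\otimes\one$.
\end{enumerate}
\end{corollary}
\begin{proof}
In each case bend the operator into a map $\Psi$ from its $X$-legs to its $Y$-legs, and write $\Psi^\dagger\Psi=v^{[k]}$ with $v$ positive. It suffices for a product decomposition that $v$ be the juxtaposition of its input half and its output half.

(a) Here $v$ has four bits and is supported on $0000$, $1100$, $0011$ and $1111$. The Pfaffian identity gives $v_{0000}v_{1111}=v_{1100}v_{0011}$, which is the required factorization.

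(b) Here $v$ acts on the Clifford algebra of $\Sigma$, and $\ip1{v1}\ne0$ unless $\rho=0$. The unitaries $\phi_\ii$ permute the generators up to sign. They carry the nested pairs of $\Sigma\bar\Sigma$ to adjacent pairs, with $1$ becoming the zero string and the $\gamma_j$ the strings of weight one.

Suppose $\ip{\gamma_j}{v\gamma_j}=0$ for all $j$. By positivity, all entries of weight two with one bit in each half vanish, and $v$ factors by (M1). Otherwise move such a $\gamma_j$ to the first position. Closing all other pairs then turns $\Psi^\dagger\Psi$ into a multiple of $\Phi_t$ with $t\ne0$. This says that the partial trace on $YX$ is not of the form $y\otimes\one$.
\end{proof}

\section{Flat Boxes and Their Wires}

Let $f\ne0$ be an available box with prime legs. For a cyclic interval $I$ of legs, the \emph{marginal} $\rho_I$ is the positive operator obtained by contracting $f$ with $f^\dagger$ along all other legs. Let $S_I$ be its support, and put $d(I)=d(S_I)$. Complementary intervals have the same nonzero spectrum and the same $d(I)$.

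An interval is \emph{flat} if its marginal is a multiple of a projection. A box is flat if all its intervals are. Let $X$ be a leg adjacent to $I$. We say that
\begin{itemize}
\item $X$ is \emph{free} from $I$ if $\rho_{IX}=\rho_I\otimes\one/d(X)$;
\item $X$ is \emph{bound} to $I$ if $I$ and $IX$ are flat and $d(IX)=d(I)/d(X)$.
\end{itemize}
If $X$ is free from $I$, it is free from all shorter intervals adjacent to it on that side. Every leg is free from the empty interval, being simple.

\begin{lemma}\label{lem:step}
Let $I$ be flat, and let $X$ be a leg adjacent to it.
\begin{enumerate}[label=(\alph*)]
\item Scale $f$ so that $\rho_I$ is a projection. Then $X$ is bound to $I$ if and only if $\tr\rho_{IX}^2=d(X)\,d(I)$.
\item If $X$ is rigid, or if $IX$ is flat, then $X$ is free from $I$ or bound to $I$.
\item Suppose $X$ is soft and not free from $I$. Then there is an available projection $B$ on $IX$ whose marginal on $I$ is a multiple of $\rho_I$, and in which $X$ is bound to $I$. If $X$ is free from a shorter interval in $f$, it is so in $B$.
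\end{enumerate}
\end{lemma}
\begin{proof}
Put $\rho=\rho_{IX}$, $S=S_I$ and $d=d(X)$. By (S1), $\rho\le d\cdot\one$. So $\tr\rho^2\le d\tr\rho=d\cdot d(I)$, with equality exactly when $\rho/d$ is a projection. This proves (a).

Bend $\rho$ into a map $\Psi:X\bar X\to\bar SS$. It sends the unit to a multiple of the unit. Scale it so that the bipositive 2-box $x=\Psi^\dagger\Psi$ has $\varepsilon(x)=1$. Then $x\le\one$ and $\tr x=d\tr\rho^2/d(I)$. So $x=\one$ if and only if $X$ is bound. Also $x=e$ if and only if $X$ is free. For rigid $X$, part (b) now follows from Lemma~\ref{lem:rigid}.

If $X$ is soft and not free, then $x=\Phi_t$ with $0<t\le1$, and $\iota=\Psi\Phi_{1/\sqrt t}$ is an isometry. For real $s$, let $B_s$ be the self-adjoint operator on $SX$ obtained by bending $\iota\Phi_s$ back. Thus $B_{\sqrt t}$ is a multiple of $\rho$.

Let $T_r$ be the box formed by $r$ copies of $\iota$ on a loop of $S$. By Theorem~\ref{thm:pure} it is $v^{[k]}$ for a matchgate $v$. Closing a pair of legs by the unit turns $T_r$ into a known multiple of $T_{r-1}$, and $T_2$ is a bending of $\iota^\dagger\iota=\one$. By (M1), $T_r$ is therefore, after normalization, the same as in the case $S=\bar X$, $\iota=\one$.

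The boxes $T_r$ determine the moments of $B_s$. So, up to scale, $B_s$ has the spectrum of the rotation of $\Phi_s$, which is that of $\Phi_{(1-s)/(1+s)}$. For $0<s<1$ this is not a multiple of a projection, which proves (b). For $s=1$ it is, and we take $B$ to be the appropriate multiple of $B_1$. The remaining claims hold because applying $\Phi_s$ commutes with partial traces over $I$ and fixes the unit.
\end{proof}

\begin{definition}
Let two legs $X,X'$ cut the remaining legs into intervals $U$ and $W$. They form a \emph{wire} if each of them is free from $U$ and from $W$.
\end{definition}

For a wire, comparing complementary intervals gives $d(X)=d(X')$ and $d(U)=d(W)$. Consequently $X$ is not free from $UX'$. So $X'$ is the first leg at which the freeness of $X$ fails, and a leg lies on at most one wire.

\begin{lemma}\label{lem:wire}
\begin{enumerate}[label=(\alph*)]
\item Suppose $U$, $XU$, $UX'$ and $XUX'$ are flat, and $X$ is free from $U$ but not from $UX'$. Then $X$ and $X'$ form a wire. In particular, every leg of a flat box lies on a wire.
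\item Moving one end of a flat interval across a rigid leg, or across a leg that lies on a wire, gives a flat interval.
\item If all but at most two of the soft legs lie on wires, the box is flat.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Put $d=d(X)$ and $d'=d(X')$. By Lemma~\ref{lem:step}(b), computing $d(XUX')/d(U)$ in two ways gives $d\cdot d'^{\,a}=d'^{\,b}/d$ with $a,b\in\{\pm1\}$. As $d,d'>1$, we get $b=1$, $a=-1$ and $d=d'$. So $X'$ is free from $U$, and $d(W)=d(U)$. Passing to complements, $d(X'W)=d(WX)=d\cdot d(W)$. So both legs are free from $W$. For the last statement, note that no leg is free from its whole complement.

(b) Shrinking an interval extends its complement, so for rigid legs we use Lemma~\ref{lem:step}(b). Let $X$ lie on a wire and be adjacent to $I$ on the side of $U$. If $I\subseteq U$, then $X$ is free from $I$. Otherwise the complement of $IX$ lies in $W$, and $X$ is free from it. In both cases $I$ is flat if and only if $IX$ is.

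(c) An interval containing at most one exceptional leg can be grown by (b) from a single leg, which is flat. Any other interval is the complement of one containing none.
\end{proof}

We shall use only the wires of soft legs. The next lemma shows that these are stable.

\begin{lemma}\label{lem:stable}
Let $X,X'$ form a wire in a flat box, with $X$ soft. Then $X'$ is soft, with the same exponent $k$. If we join two adjacent legs other than $X$ and $X'$, and the result is nonzero, then $X,X'$ still form a wire.
\end{lemma}
\begin{proof}
Restrict $U$ and $W$ to their supports. All marginals on two adjacent legs of the resulting four-legged box are scalars. So, after scaling and renaming duals, this box is a unitary $c:XU\to WX'$, and the rotation $\hat c:\bar XW\to U\bar X'$ of its inverse is unitary too. These crossings satisfy both Reidemeister II moves. Hence the unitary
\[
\beta=(\hat c\otimes\one)(\one\otimes c):\ (\bar XX)U\longrightarrow U(\bar X'X')
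\]
carries $e\otimes\one$ to $\one\otimes e$.

The normalized partial trace of $\beta(\Phi_t\otimes\one)\beta^\dagger$ over $U$ is a curve of available 2-boxes through $e$ and $\one$. So $X'$ is soft. It has the same $k$, since $d(X')=d(X)$.

By symmetry suppose that the joined legs lie in $U$. Joining them applies an available map $x\ne0$ to $U$. Clearly $X$ and $X'$ remain free from the new interval $U$. Put $y=x^\dagger x$. The two new marginals on $W$ and one adjacent leg are, up to scalars, $c(\one\otimes y)c^\dagger$ and $\hat c^\dagger(y\otimes\one)\hat c$.

The positive operator $R=\beta^\dagger(y\otimes\one)\beta$ commutes with $e\otimes\one$, and equals $e\otimes y$ on its range. By Corollary~\ref{cor:split}(a), $R=\Phi_t\otimes y$ with $t\ge0$. Taking traces gives $t=1$. So
\[
\one_{\bar X}\otimes c(\one\otimes y)c^\dagger=\hat c^\dagger(y\otimes\one)\hat c\otimes\one_{X'} .
\]
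Both sides thus act as the identity on $\bar X$ and on $X'$. This says that $X$ and $X'$ are free from $W$.
\end{proof}

\begin{theorem}\label{thm:compose}
A planar diagram of flat available boxes is zero or flat. The wires of its soft legs are obtained by following the wires of the individual boxes.
\end{theorem}
\begin{proof}
Build the diagram by juxtaposing boxes and joining adjacent legs. Juxtaposition preserves flatness and wires. By Lemma~\ref{lem:stable}, a join preserves all soft wires that do not involve the joined legs. So at most two soft legs lose their partners, and the result is flat by Lemma~\ref{lem:wire}(c). By Lemma~\ref{lem:wire}(a) these two legs lie on wires. All other soft legs are taken, so they are partners.
\end{proof}

An operator on $X_1\cdots X_n$ is a box with two rows of $n$ legs.

\begin{lemma}\label{lem:proj}
Let $P$ be a nonzero available projection on a product $X_1\cdots X_n$ of primes. Suppose that all intervals within one row are flat. Then $P$ is a flat box. Each soft leg is wired either within its row or to its copy in the other row.
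\end{lemma}
\begin{proof}
Let $C_j$ be the interval formed by $X_{j+1},\dots,X_n$ in both rows. We show by downward induction on $j$ that $C_j$ is flat, finding the wires on the way. The lemma then follows from Lemma~\ref{lem:wire}(c).

Assume that $C=C_j$ is flat. Write $X=X_j$, $Y_1=X_1\cdots X_{j-1}$ and $Y_2=X_{j+1}\cdots X_n$. If $X$ is not free from both $Y_1$ and $Y_2$, then it is wired within each row, by Lemma~\ref{lem:wire}(a). In this case, and also when $X$ is rigid, $C_{j-1}$ is flat by Lemma~\ref{lem:wire}(b).

So let $X$ be soft and free from both, and let $S$ be the support of $Y_1$. The marginal of $P$ on $SX$ is a scalar. Bend $P$ into a map $\Psi$ from $C$ to the algebra $\bar X\bar SSX$. Its range contains the unit. Since $C$ is flat, the bipositive operator $\Psi\Psi^\dagger$ is a multiple of a projection. By (S4) the range $E$ of $\Psi$ is a $*$-subalgebra. We identify it with the support of $C$.

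Let $A=\bar XX$. Since $X$ is free from $Y_2$, the conditional expectation onto $A$ maps $E$ to the unit. Thus the normalized trace of a product of an element of $E$ and one of $A$ factorizes. This has two consequences. First, both copies of $X$ are free from $C$. Second, multiplication maps $A\otimes E$ and $E\otimes A$ isometrically into the algebra.

Let $T:A\otimes E\to E\otimes A$ be the first isometry followed by the adjoint of the second. The contraction $T^\dagger T$ is the identity on $1\otimes E$ and on $A\otimes1$. In particular it commutes with $e\otimes\one$. By Corollary~\ref{cor:split}(a) it is a tensor product, and hence the identity.

The diagram of $T$ is a bending of the marginal $\rho_{XCX}$. Scale so that $\rho_{XC}$ is a projection. Inserting the unit of $A$ twice shows that the two diagrams then have the same scale. So
\[
\tr\rho_{XCX}^2=\tr T^\dagger T=d(X)^2d(C)=d(X)\,d(XC).
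\]
By Lemma~\ref{lem:step}(a), the second copy of $X$ is bound to $XC$. So $C_{j-1}$ is flat, and the two copies of $X$ form a wire by Lemma~\ref{lem:wire}(a).
\end{proof}

We can now prove the normal form.

\begin{theorem}\label{thm:normal}
Every nonzero available box $f$ with prime legs is a planar diagram of one flat available box and finitely many 2-boxes $\Phi_t$ on soft strands.
\end{theorem}
\begin{proof}
We sweep the legs from left to right. At each moment we hold an available box $g$ from which $f$ is obtained, up to a scalar, by attaching 2-boxes $\Phi_t$ and joining legs. The legs of $g$ are $I\,\Sigma\,R$, where
\begin{itemize}
\item all subintervals of $I$ are flat;
\item $\Sigma$ is an alternating word in one soft prime and its dual;
\item $R$ consists of the legs of $f$ not yet reached.
\end{itemize}
Initially $g=f$, and $I$ and $\Sigma$ are empty. When $\Sigma$ and $R$ are both empty, $g$ is flat.

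If $\Sigma$ is empty, take the first leg of $R$. If it is rigid, append it to $I$, using Lemma~\ref{lem:wire}(b). If it is soft, let it be $\Sigma$. For nonempty $\Sigma$, apply Corollary~\ref{cor:split}(b) to $\rho_{I\Sigma}$.

\medskip\noindent\textbf{Case 1: $\rho_{I\Sigma}$ is a tensor product.}
By Theorem~\ref{thm:pure} and (M2), an invertible product of 2-boxes on $\Sigma$ turns $\rho_\Sigma$ into a tensor product of single strands and boxes $\Phi_0,\Phi_\infty$. This changes $\rho_I$ only by a scalar. Now all subintervals of $I\Sigma$ are flat, and we append $\Sigma$ to $I$.

\medskip\noindent\textbf{Case 2: after a unitary on $\Sigma$, its first leg $X$ is not free from $I$.}
Let $J$ be the shortest suffix of $I$ from which $X$ is not free. Let $B$ be the projection on $JX$ given by Lemma~\ref{lem:step}(c). All intervals within a row of $B$ are flat, so $B$ is flat by Lemma~\ref{lem:proj}. In each row, $X$ is wired to the first leg $X_0$ of $J$. So $X_0$ is soft.

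Bend the input leg $X$ of $B$ to obtain a map $w:J\to JX\bar X$. Both $w^\dagger w$, and $w$ followed by joining $X$ to $\bar X$, equal $\tr_XB$. This is a multiple of the support projection of $J$. Replace $g$ by $g'=wg$, whose legs are
\[
(IX)\,(\bar X\Sigma)\,R .
\]
We recover $g$ from $g'$ by joining the two new legs.

Let $P$ be the support projection of $I$, which is a flat box by Lemma~\ref{lem:proj}. The marginal of $g'$ on $IX\bar X$ is proportional to that of the diagram $wP$. This diagram is flat by Theorem~\ref{thm:compose}. So all subintervals of $IX$ are flat, and the invariant is restored.

\medskip
It remains to show that Case 2 cannot repeat forever. Call a soft leg of $I$ \emph{loose} if it is not wired to another leg of $I$. By Lemma~\ref{lem:wire}(a) this depends only on $\rho_I$, and the loose legs are those wired to their copies in $P$.

The leg $X_0$ is loose. Indeed, it is not wired within $J$, because in $B$ its partner is $X$. Suppose it were wired to an earlier leg of $I$. Write $J=X_0J'$. Then in $g$ the leg $X_0$ would be free from $J'X$. As $X$ is free from $J'$, it would follow that $X$ is free from $J$, a contradiction.

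Now follow the wires of $wP$. The output legs $X_0$ and $X$ are partners. Every other soft leg of $J$ either keeps its partner within $J$ or passes straight through $w$. So $IX$ has exactly one loose leg fewer than $I$. After finitely many steps we reach Case 1.
\end{proof}

\section{Evaluation of Closed Diagrams}\label{sec:eval}

We first treat diagrams in which all boxes are flat.

\begin{lemma}\label{lem:unit}
Let $\mathcal B$ be a finite set of flat available boxes. The values of closed diagrams over $\mathcal B$ lie in $\mathcal U\cup\{0\}$ for a finitely generated group $\mathcal U$. They are computable in $\mathrm{FP}^{\mathrm{LWPP}}$.
\end{lemma}
\begin{proof}
Build a diagram of value $Z\ne0$ by juxtapositions and joins, and follow the squared norm. A juxtaposition multiplies it by one of finitely many numbers. Before a join of legs $X\bar X$, their marginal is a multiple of a projection $P$, by Theorem~\ref{thm:compose}. Since the result is nonzero, $Pe=e$, and the squared norm is multiplied by $d(X)/\tr P$. This number also comes from a finite set. So $Z\bar Z$ is a product of numbers from a fixed finite set.

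By (S2), $Z$ is a sum of products of numbers from another fixed finite set. Choose a number field containing both sets and closed under conjugation. Choose a finite conjugation-invariant set $S$ of places outside which all these nonzero numbers are units. Then $Z$ and $\bar Z$ are $S$-integers whose product is an $S$-unit. So $Z$ lies in the group $\mathcal U$ of $S$-units, which is finitely generated.

For a diagram of size at most $n$, the height of $Z$ is $O(n)$. So its exponents with respect to fundamental $S$-units are $O(n)$. Hence $Z$ belongs to a list $z_1,\dots,z_N$, including $0$, that depends only on $n$ and is computable in time $n^{O(1)}$.

Clear denominators, and combine the coordinates in the number field into one integer. Then $Z$ is encoded by a GapP function $g$, and the $z_j$ by distinct integers $c_j$. The GapP function
\[
\prod_{i\ne j}(g-c_i)\cdot\prod_{l\ne j}\ \prod_{i\ne l}(c_l-c_i)
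\]
vanishes if $Z\ne z_j$. If $Z=z_j$, it equals a nonzero number that depends only on $n$. So the question ``$Z=z_j$?'' is in LWPP.
\end{proof}

The 2-box $\Phi_t$ is flat exactly when $|t|$ and $|(1-t)/(1+t)|$ both lie in $\{0,1,\infty\}$. This gives six values of $t$. The three pairs $\{0,\infty\}$, $\{\pm1\}$ and $\{\pm\ii\}$ correspond to the three ways of wiring the four legs.

Now consider a closed diagram of flat available boxes and of further 2-boxes $\Phi_{t_a}$, which we call \emph{slots}. The soft wires of the flat boxes join the legs of the slots into a 4-regular graph $H$, which need not be planar. By Lemma~\ref{lem:stable}, the exponent $k$ has a constant value $k_C$ on each component $C$ of $H$.

Setting all $t_a=0$ decomposes $H$ into closed curves. If two different curves meet at a slot, we regard that slot as the rotation of a 2-box on the dual strand. This changes its pairing at parameter $0$ and merges the two curves. So we may assume that each component is a single closed curve, its \emph{tour}, which passes twice through each of its slots.

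Two slots $a,b$ are \emph{interlaced} if they occur in the order $abab$ on one tour. For a set $S$ of slots, let $\operatorname{cr}(S)$ be the number of interlaced pairs in $S$.

\begin{lemma}\label{lem:pf}
Let $Z(t)$ be the value of the diagram. If $Z(0)=0$, then $Z$ vanishes identically. Otherwise there are $\theta_a\in\{\pm1,\pm\ii\}$ such that
\[
Z(t)=Z(0)\prod_C\Bigl(\sum_{S\subseteq C}(-1)^{\operatorname{cr}(S)}\prod_{a\in S}\theta_at_a\Bigr)^{k_C},
\]
and each inner sum is a Pfaffian of order $2|C|$.
\end{lemma}
\begin{proof}
Assume $Z\not\equiv0$. By Theorem~\ref{thm:four} and Lemma~\ref{lem:root}, $Z=c\prod_kP_k^k$. Let $P=\prod_kP_k$. This polynomial is multi-affine. Write $m(S)$ for its coefficient of $\prod_{a\in S}t_a$.

Give flat values to all slots except $a$. By Theorem~\ref{thm:compose}, the rest of the diagram is zero or a multiple of a flat $\Phi_s$, whose wiring is found by following wires. Since $\tr(\Phi_s\Phi_t)=(1+st)^k$, we obtain the following rule.
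\begin{quote}
Unless it vanishes, $P$ is proportional to $1+st_a$ as a function of $t_a$. If, at $t_a=0$, the two passes through $a$ lie on different curves, then $s\in\{0,\infty\}$. Otherwise $s$ lies in $\{\pm1\}$ or in $\{\pm\ii\}$, and which of the two is determined by the wiring.
\end{quote}
Here $s=\infty$ means that $P$ is proportional to $t_a$. Setting a slot to $\infty$ means taking the leading coefficient in its variable.

Give the other slots values in $\{0,\infty\}$. This does not change the tours. By the rule, for $a\notin S$ the coefficients $m(S)$ and $m(S\cup a)$ vanish together, and otherwise their ratio is a fourth root of unity that depends on $S$ only through its sign. So all coefficients are nonzero. In particular $Z(0)\ne0$. Normalize $m(\emptyset)=1$, put $\theta_a=m(\{a\})$, and use the variables $u_a=\theta_at_a$. Now all coefficients are $\pm1$, and those of degree one are $1$.

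Next give values in $\{0,\infty\}$ to all slots except $a$ and $b$. Up to sign, $P$ becomes
\[
1+\alpha u_a+\beta u_b+\gamma u_au_b,\qquad\alpha,\beta,\gamma\in\{\pm1\}.
\]
Put $u_b=\beta$. The slot $b$ then has the same wiring as the rest of the diagram around it, so it splits its tour into two curves. The two passes through $a$ lie on different curves exactly when $a$ and $b$ are interlaced. The polynomial is now $2+(\alpha+\beta\gamma)u_a$. By the rule, it is constant exactly in the interlaced case. So $\alpha\beta\gamma=-1$ if and only if $a,b$ are interlaced. Induction on $|S|$ shows that the coefficient of $\prod_{a\in S}u_a$ is $(-1)^{\operatorname{cr}(S)}$. This gives the product formula.

Number the $2|C|$ passes along the tour of $C$. Let $J$ be the skew-symmetric matrix with all entries above the diagonal equal to $1$. Let $N$ be skew-symmetric with $N_{ij}=(-1)^{i+j-1}u_a$ when $i<j$ are the two passes through $a$, and with no other entries above the diagonal. By the expansion in~\cite{Ste},
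\[
\Pf(J+N)=\sum_{I}(-1)^{\sum_{i\in I}i-|I|/2}\Pf(N_I)\Pf(J_{I^c}),
\]
where $I$ ranges over sets of even size. Every $\Pf(J_{I^c})$ equals $1$. The term of $I$ vanishes unless $I$ is the set of passes of some $S\subseteq C$, and then it equals $(-1)^{\operatorname{cr}(S)}\prod_{a\in S}u_a$.
\end{proof}

\section{Main Theorem}

We now assemble the proof. A flowchart follows it.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume that $\Pi$ is not \numP-hard. Factor $V$ into primes, so that instances become closed diagrams over finitely many available boxes with prime legs. We may discard boxes that are zero. Apply Theorem~\ref{thm:normal} once to each of the others.

Let $\mathcal B$ consist of the resulting flat boxes, together with the six flat 2-boxes of each soft prime that occurs. The remaining 2-boxes are the slots. Their parameters come from a fixed finite set and avoid $0$, $\infty$ and $\pm1$. So rotating a slot keeps its parameter finite, and introduces a fixed nonzero scalar.

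Let $\mathcal G$ be the finite set of available tensors that (S2) gives for $\mathcal B$. By Lemma~\ref{lem:interp}, $\PlH(\mathcal G)\le_T\Pi$. Let $\mathcal U$ be the group of Lemma~\ref{lem:unit}, enlarged by the finitely many scalars introduced above and in (S2).

Given $\Omega$, the algorithm substitutes the normal forms, follows the wires to find $H$, and chooses the tours. It queries $Z(0)$, and outputs $0$ if this vanishes. For each slot $a$ it then queries the four diagrams with $t_a\in\{\pm1,\pm\ii\}$ and all other parameters $0$. By Lemma~\ref{lem:pf}, exactly one of them vanishes, namely the one with $t_a=-1/\theta_a$. This determines $\theta_a$.

Lemma~\ref{lem:pf} now gives the required formula, with $u$ equal to $Z(0)$ times a product of fixed scalars. The bound on $k$ follows from $2^k=d(X)^2\le q^2$.

Every query is a closed diagram over $\mathcal B$. By Lemma~\ref{lem:unit}, the answers lie in $\mathcal U\cup\{0\}$, and $\Pi\in\mathrm{FP}^{\mathrm{LWPP}}$. If $\Pi$ were also \numP-hard, then $\mathrm{PP}\subseteq\mathrm P^{\mathrm{LWPP}}$. This gives $\mathrm{PP}^{\mathrm{PP}}\subseteq\mathrm{PP}^{\mathrm{LWPP}}=\mathrm{PP}$, and the counting hierarchy collapses to PP.
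\end{proof}

\begin{remark}
The proof identifies the hard cases. Hardness was derived in only two places: from a soft prime with $\delta^2\ne2$, and from an available box on one soft prime that is not the $k$th power of a matchgate. If neither exists, the algorithm applies. We do not claim that this criterion is decidable.
\end{remark}

\begin{remark}
In the second case of Theorem~\ref{thm:main}, $\Pi$ is polynomial-time equivalent to the evaluation of closed diagrams over $\mathcal B$. So an FP versus \numP-hard dichotomy for this class would follow from a polynomial-time algorithm for diagrams of flat boxes. We leave that question open.
\end{remark}

\medskip
\noindent\textbf{Flowchart of the proof:}

\begin{center}
\begin{tikzpicture}[>=stealth,
 b/.style={draw,rounded corners,align=center,minimum height=.9cm,font=\small}]
\node[b] (a) at (0,0) {Factor each edge into prime strands};
\node[b] (b) at (0,-1.5) {2-boxes on soft primes\\ (Theorem~\ref{thm:four})};
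\node[b] (c) at (0,-3) {All boxes on one soft prime\\ (Theorem~\ref{thm:pure})};
\node[b] (d) at (0,-4.5) {Wires and normal form\\ (Theorems~\ref{thm:compose} and~\ref{thm:normal})};
\node[b] (e) at (-2.6,-6) {Flat factor (Lemma~\ref{lem:unit})};
\node[b] (f) at (2.6,-6) {Pfaffians (Lemma~\ref{lem:pf})};
\node[b] (g) at (7.2,-1.5) {\numP-hard\\ (Tutte polynomial)};
\node[b] (h) at (7.2,-3) {\numP-hard\\ (Boolean planar \#CSP)};
\draw[->] (a)--(b); \draw[->] (b)--(c); \draw[->] (c)--(d);
\draw[->] (d)--(e); \draw[->] (d)--(f);
\draw[->] (b)--node[above,font=\small]{$\delta^2\ne2$}(g);
\draw[->] (c)--node[above,font=\small]{not a matchgate}(h);
\end{tikzpicture}
\end{center}

\end{document}
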